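\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\M}{M}
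\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CAT}{CAT}

\title{Linear hyperbolic groups that are not linear over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct word hyperbolic groups that are linear over $\Q$ but not over $\Z$. More precisely, for every integer $m\geq2$ we give a $\CAT(-1)$ group which is linear over an integral domain $R$ of characteristic zero if and only if $m$ is invertible in $R$. These groups admit Anosov representations, yet they embed in no lattice of a real semisimple Lie group with finite center. They are obtained by identifying two closed geodesics of a closed quaternionic hyperbolic manifold. The construction combines arithmetic bending with strong approximation, as in Audibert's work on surface subgroups of uniform lattices.
\end{abstract}

\maketitle

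\section*{Introduction}

Let $R$ be a commutative ring. A group is \emph{linear over $R$} if it embeds in $\GL_d(R)$ for some $d$, and \emph{linear} if it is linear over $\C$. The groups that are linear over $\Z$ are the subgroups of arithmetic groups. Many finitely presented linear groups are not of this kind, for instance $\SL_2(\Z[1/p])$ and the Baumslag--Solitar group $\langle a,t\mid tat^{-1}=a^p\rangle$. These examples are far from being word hyperbolic, and one is led to the following question.
\begin{center}
\emph{Is every linear hyperbolic group linear over $\Z$?}
\end{center}

The answer is positive for the main known families. Cubulated hyperbolic groups are linear over $\Z$ by the work of Agol \cite{Agol} and Haglund--Wise \cite{HW}. This covers all closed hyperbolic $3$-manifold groups, even those whose holonomy has non-integral traces. Lattices of $\Sp(n,1)$, $n\geq2$, and of $\mathrm{F}_4^{-20}$ are arithmetic by Corlette \cite{Corlette} and Gromov--Schoen \cite{GS}. Uniform lattices of $\SU(n,1)$, $n\geq2$, have integral traces by Esnault--Groechenig \cite{EG}, see \cite{BU}. In the other direction, Kapovich \cite{Kapovich}, Canary--Stover--Tsouvalas \cite{CST} and Tholozan--Tsouvalas \cite{TT2} used superrigidity to build hyperbolic groups that are not linear at all. These do not distinguish $\Z$ from $\C$. As far as we know, the question above was open, even for groups that admit an Anosov representation.

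We answer it in the negative. In fact the primes that have to be inverted can be prescribed.

\begin{theorem}
\label{theomain}
For every integer $m\geq2$ there is a torsion-free hyperbolic group $H_m$ with the following property: $H_m$ is linear over an integral domain $R$ of characteristic zero if and only if $m$ is invertible in $R$.
\end{theorem}

Thus $H_m$ is linear over $\Q$, but not over $\Z$, over $\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$, or over $\Z_p$ when $p$ divides $m$. The group is an HNN extension
$$H_m=\langle\,\Gamma,\,t\mid tat^{-1}=b\,\rangle,$$
where $\Gamma$ is a uniform lattice of $\Sp(2,1)$ and $a,b\in\Gamma$ represent disjoint simple closed geodesics of the same length. Theorem \ref{theomain} follows from the next statement.

\begin{theorem}
\label{theoprecise}
For every $m\geq2$ one can choose $\Gamma$, $a$ and $b$ so that the following hold.
\begin{enumerate}
\item The group $H_m$ acts freely, properly and cocompactly on a $\CAT(-1)$ space.
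\item It has a faithful $P_1$-Anosov representation in $\GL_{226}(\R)$, and it embeds in $\GL_d(\Z[1/m])$ for some $d$.
\item If $R$ is an integral domain of characteristic zero in which $m$ is not invertible, then $\Gamma$ has finite image under every homomorphism $H_m\to\GL_d(R)$.
\end{enumerate}
\end{theorem}

Our method comes from Audibert's construction of Zariski-dense Hitchin representations in uniform lattices \cite{Audibert}. He starts from an arithmetic representation which is too degenerate and bends it along a closed curve, in the sense of Johnson and Millson \cite{JM}. The bending matrix is an integral element of the centralizer of the curve, so no denominators appear. Strong approximation then controls the result at the finite places. We follow the same plan. The elements $a$ and $b$ are conjugate by a matrix $c$ with coefficients in $\Z[1/m]$. Sending $t$ to $c$ defines a representation of $H_m$ which is not faithful. Bending it by an integral reflection that commutes with $a$ gives (2).

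Strong approximation is what lets us also arrange (3). The model is the Baumslag--Solitar group. In a faithful representation of that group a power of $a$ is unipotent, and its logarithm is conjugate to $p$ times itself. No element of $\GL_d(\Z)$ can realize such a conjugation. A hyperbolic group contains no Baumslag--Solitar group, but it can carry the same phenomenon infinitesimally. For each prime $p$ dividing $m$, we choose $a$ and $c$ so that the $p$-adic logarithm of $b$ is $p$ times a $\Z_p$-linear combination of conjugates of the logarithm of $a$. Superrigidity transports this relation to every representation of $\Gamma$.

The closest earlier results concern (2). Following Shalen \cite{Shalen}, linearity of doubles along maximal cyclic subgroups was studied by Tholozan--Tsouvalas \cite{TT1} and Douba--Tsouvalas \cite{DouT}. Dey and Tsouvalas \cite{DeyT} constructed Anosov representations of doubles, and of some HNN extensions, of finite index subgroups of rank one lattices. We give a direct proof of (2) because we need to control denominators. The use of a reflection subject to a sign condition goes back to Tits and Vinberg \cite{Vinberg}, see also \cite{DGK}. Our estimate on products of matrices is of the type found in Benoist \cite{Benoist}, and the use of superrigid vertex groups is taken from \cite{CST,TT1,TT2}. The main new point is the obstruction (3), together with the fact that it is compatible with (1) and (2).

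Much work has gone into finding Anosov subgroups inside lattices. Theorem \ref{theoprecise} shows that some Anosov groups never occur there.

\begin{corollary}
\label{corlattice}
The group $H_m$ is not isomorphic to a subgroup of a lattice in a connected semisimple real Lie group with finite center.
\end{corollary}

Our groups do not bear on the different question of whether every linear hyperbolic group admits an Anosov representation, see \cite{BPS}.\\

\noindent
\textbf{Organisation of the paper.} Section 1 introduces the arithmetic group we work with and states the results that we quote. Section 2 constructs the bending matrix and estimates the eigenvalues of bent products. In Section 3 we choose $a$, $b$, $c$ and $\Gamma$. Theorem \ref{theoprecise} and its consequences are proved in Section 4.\\

\noindent
\textbf{Notation.} The integer $m\geq2$ is fixed. We write $\HH$ for Hamilton's quaternions and $\cO_E$ for the ring of integers of a number field $E$. The moduli of the eigenvalues of a real matrix $T$ are denoted by $\lambda_1(T)\geq\lambda_2(T)\geq\cdots$.

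\tableofcontents

\section{Background}

\subsection{An arithmetic lattice of $\Sp(2,1)$}

Let $F=\Q(\sqrt2)\subset\R$. Consider the quaternion algebra $A=(-1,-1)_F\subset\HH$ and its order $\cO=\cO_F[i,j]$. Endow the right $A$-module $A^3$ with the Hermitian form
$$h(x,y)=\overline{x_1}y_1+\overline{x_2}y_2-\sqrt2\,\overline{x_3}y_3.$$
The unitary group of $h$ is an $F$-form of $\Sp_6$. Let $\bG$ be its restriction of scalars to $\Q$. It is simply connected and almost $\Q$-simple. A $\Z$-basis of $\cO^3$ realizes $\bG$ as a subgroup of $\SL_{24}$, and we use this embedding to define $\bG(\Z)$, $\bG(\Z[1/m])$, $\bG(\Z_p)$ and congruences.

We have $\bG(\R)=\Sp(2,1)\times\Sp(3)$. Put $G=\Sp(2,1)$ and regard $\bG(\Q)$ as a subgroup of $G$. Since the second factor is compact, all elements of $\bG(\Q)$ are semisimple and $\bG(\Z)$ is a uniform lattice of $G$. Its principal congruence subgroups of level at least $3$ are torsion-free.

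The symmetric space $X$ of $G$ is the set of negative lines of $(\HH^3,h)$, and $\partial X$ is the set of isotropic lines. We normalize the distance $d$ on $X$ so that the curvature lies in $[-4,-1]$. Two distinct isotropic lines are never orthogonal.

\subsection{Congruence subgroups}

\begin{theorem}[Strong approximation, Theorem 7.12 in \cite{PR}]
\label{theoSA}
The group $\bG(\Z)$ is dense in $\prod_p\bG(\Z_p)$, and $\bG(\Z[1/m])$ is dense in $\prod_{p\mid m}\bG(\Q_p)$.
\end{theorem}

In particular finite index subgroups of $\bG(\Z)$ are Zariski-dense in $\bG$.

\begin{theorem}[Chevalley, Th\'eor\`eme 1 in \cite{Chevalley}]
\label{theoChevalley}
Let $J$ be a finitely generated subgroup of the multiplicative group of a number field and let $n\geq1$. There is an integer $Q$ prime to $m$ such that every $x\in J$ with $x\equiv1\bmod Q$ is the $n$-th power of an element of $J$.
\end{theorem}

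\begin{lemma}
\label{lemmaclosed}
Let $a,g\in\bG(\Z[1/m])$ with $g\notin\langle a\rangle$. There is an integer $Q$ prime to $m$ such that $g$ is not congruent modulo $Q$ to any power of $a$.
\end{lemma}

\begin{proof}
If $g$ and $a$ do not commute, any large enough prime will do. Otherwise they are simultaneously diagonalizable over a number field. Let $J$ be the group generated by their eigenvalues, so that $a$ and $g$ can be seen as elements of $J^{24}$. The abelian group $J^{24}/\langle a\rangle$ is finitely generated. Hence there is $n\geq1$ such that the class of $g$ is not an $n$-th power in it. Let $Q$ be given by Theorem \ref{theoChevalley}. If $ga^{-j}\equiv1\bmod Q$, then the eigenvalues of $ga^{-j}$ are congruent to $1$ modulo $Q$. So $ga^{-j}$ is an $n$-th power in $J^{24}$, against the choice of $n$.
\end{proof}

\subsection{Superrigidity}

\begin{theorem}[Corlette \cite{Corlette}, Gromov--Schoen \cite{GS}]
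\label{theosuperrigidity}
Let $\Gamma$ be a finite index subgroup of $\bG(\Z)$, let $\KK$ be a field of characteristic zero and let $\rho:\Gamma\to\GL_d(\KK)$ be a homomorphism. There is a morphism of $\KK$-algebraic groups $\pi:\bG\to\GL_d$ which agrees with $\rho$ on a finite index subgroup of $\Gamma$.
\end{theorem}

This is the usual consequence of archimedean and $p$-adic superrigidity, see \S16.1 and \S16.4 of \cite{Morris} and also \cite{FH}. It is generally stated for $\KK=\C$. The general case follows because the coefficients of $\rho$ generate a field that embeds in $\C$. The morphism $\pi$ is defined over this field, since it sends a Zariski-dense set of rational points to points over it.

\subsection{Anosov representations}

Anosov representations were introduced by Labourie \cite{Labourie} and Guichard--Wienhard \cite{GW}. We only need the following characterization. Given a word metric on a group $H$, the \emph{stable length} of $w\in H$ is $|w|_\infty=\lim_n|w^n|/n$. It is invariant under conjugation and at most $|w|$.

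\begin{theorem}[Kassel--Potrie \cite{KP}]
\label{theoKP}
Let $H$ be a hyperbolic group. A representation $\rho:H\to\GL_d(\R)$ is $P_1$-Anosov if and only if there is $\kappa>0$ such that
$$\log\frac{\lambda_1(\rho(w))}{\lambda_2(\rho(w))}\geq\kappa|w|_\infty\quad\text{for all }w\in H.$$
\end{theorem}

\section{Bending along a closed geodesic}
\label{sectionbending}

In this section we fix an element $a\in\bG(\Z)$ of infinite order. It translates along a geodesic $\alpha$ of $X$ by some length $\ell>0$. Let $\alpha^+$ and $\alpha^-$ be its attracting and repelling points.

Choose vectors $e_\pm$ spanning $\alpha^\pm$ with $h(e_+,e_-)=-1$. Let $o\in\alpha$ be the line spanned by $e_++e_-$ and let $K<G$ be its stabilizer. Let $\phi_s\in G$ send $e_\pm$ to $e^{\pm s}e_\pm$ and fix the orthogonal of $\{e_+,e_-\}$. It translates along $\alpha$ by $s$. The subgroup $M<K$ fixing $\alpha$ pointwise commutes with $\phi_s$ and multiplies $e_+$ and $e_-$ by unit quaternions. We have $a\in\phi_\ell M$.

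\subsection{A representation of $\Sp(2,1)$}

Let $U$ be the $15$-dimensional real vector space of $h$-self-adjoint endomorphisms of $\HH^3$. The group $G$ acts on $U$ by conjugation and preserves the symmetric bilinear form $\beta(S,T)=\mathrm{Re}\Tr(ST)$. For $x\in\HH^3$ let $\xi(x)\in U$ be the map $y\mapsto x\,h(x,y)$. Then $\xi$ is $G$-equivariant, $\xi(xq)=|q|^2\xi(x)$ for $q\in\HH$, and
\begin{equation}
\label{eqsquare}
\beta(\xi(x),\xi(y))=|h(x,y)|^2.
\end{equation}

Set
$$W=(U\otimes U)\oplus\R,$$
with $G$ acting trivially on the last summand. It has dimension $226$, and we use the same letter for an element of $G$ and for its action on $W$. We still write $\beta$ for the form $\beta\otimes\beta$, extended by zero on the last summand. The free $\cO_F$-module $U\cap\M_3(\cO)$ provides a basis of $U$, hence of $W$. In this basis $\beta$ has coefficients in $\cO_F$ and $\bG(\Z[1/m])$ acts by matrices with coefficients in $\cO_F[1/m]$.

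The eigenvalues of $\phi_s$ on $U$ are the $e^{js}$ with $j=-2,\dots,2$, and for $j=\pm2$ the eigenspace is the line $\R\,\xi(e_\pm)$. On $W$ they are the $e^{js}$ with $j=-4,\dots,4$, and for $j=\pm4$ the eigenspace is spanned by
$$\eta_\pm=\xi(e_\pm)\otimes\xi(e_\pm).$$
Fix a $K$-invariant Euclidean norm on $W$ for which the $\phi_s$ are symmetric. Since $\beta(\eta_+,\eta_-)=1$, the orthogonal projection onto $\R\eta_+$ is $\Pi:w\mapsto\beta(\eta_-,w)\eta_+$. In operator norm,
\begin{equation}
\label{eqnorms}
\|\phi_s\|=e^{4|s|},\qquad\|{\wedge^2}\phi_s\|=e^{7|s|},\qquad\|e^{-4s}\phi_s-\Pi\|\leq e^{-s}\ \text{ if }s\geq0.
\end{equation}

The group $K$ is transitive on $\partial X$ and the stabilizer $M$ of $\alpha^+$ fixes $\eta_+$. So there is a continuous $K$-equivariant map $\eta:\partial X\to W$ with $\eta(\alpha^+)=\eta_+$. As some element of $K$ exchanges $e_+$ and $e_-$, we also have $\eta(\alpha^-)=\eta_-$.

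\subsection{The bending matrix}

The lines $\R\,\xi(e_\pm)$ are eigenlines of $a$ for simple real eigenvalues, so they are defined over a real number field $E\supset F$. Let $v$ be a positive multiple of $\xi(e_+)\otimes\xi(e_-)$ with coordinates in $\cO_E$. It is fixed by $M$ and by the $\phi_s$, and $\beta(v,v)=0$.

\begin{definition}
The \emph{bending matrix} is the endomorphism of $W$ given by
$$B(w,\tau)=(w,\tau)+\big(\beta(v,w)-2\tau\big)(v,1),\qquad w\in U\otimes U,\ \tau\in\R.$$
\end{definition}

The linear form $\beta(v,w)-2\tau$ takes the value $-2$ at $(v,1)$. Hence $B^2=1$ and $B\in\GL_{226}(\cO_E)$. Moreover $B$ commutes with $M$ and with the $\phi_s$, and therefore with $a$.

Let $Z\subset\partial X$ be the set of endpoints of the rays that leave $o$ orthogonally to $\alpha$. It is compact and contains neither $\alpha^+$ nor $\alpha^-$.

\begin{lemma}
\label{lemmapositive}
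There is $\varepsilon>0$ such that for all $x,y\in Z$ and $s\in\R$,
$$\beta\big(\eta(y),\phi_sB\,\eta(x)\big)\geq\varepsilon e^{4|s|}.$$
\end{lemma}

\begin{proof}
The left-hand side equals
$$\beta\big(\eta(y),\phi_s\eta(x)\big)+\beta(v,\eta(x))\,\beta(v,\eta(y)).$$
By \eqref{eqsquare} the first term is nonnegative. The second is positive on $Z\times Z$, again by \eqref{eqsquare}, and does not depend on $s$. This gives the inequality for $s$ in any bounded interval. When $s\to\pm\infty$, the first term divided by $e^{4|s|}$ converges uniformly to $\beta(\eta(y),\eta_\pm)\,\beta(\eta_\mp,\eta(x))$, which is also positive on $Z\times Z$.
\end{proof}

\subsection{Eigenvalues of bent products}

For $g\in G$ put $D(g)=d(\alpha,g\alpha)$. When $D(g)>0$, the geodesics $\alpha$ and $g\alpha$ have a unique common perpendicular. Define $\sigma=\sigma(g)$ and $\sigma'=\sigma'(g)$ by requiring that it joins $\phi_\sigma o$ to $g\phi_{-\sigma'}o$. The Cartan decomposition of $\phi_{-\sigma}g\phi_{-\sigma'}$ gives
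\begin{equation}
\label{eqdecomposition}
g=\phi_\sigma\,k\,\phi_{D(g)}\,k'\,\phi_{\sigma'}\qquad\text{with }k,k'\in K,\quad k\alpha^+\in Z,\quad k'^{-1}\alpha^-\in Z.
\end{equation}
Replacing $g$ by $a^jga^{j'}$ leaves $D(g)$ unchanged, adds $j\ell$ to $\sigma$ and adds $j'\ell$ to $\sigma'$.

\begin{proposition}
\label{propgap}
There is $D_0\geq1$, depending only on the choices made in this section, with the following property. Let $n\geq1$ and let $g_1,\dots,g_n\in G$ satisfy $D(g_i)\geq D_0$. Taking indices modulo $n$, put
$$s_i=\sigma'(g_{i-1})+\sigma(g_i),\qquad T=\sum_{i=1}^n\big(D(g_i)+|s_i|\big).$$
Then the product $P=Bg_1Bg_2\cdots Bg_n$ satisfies $\lambda_1(P)/\lambda_2(P)\geq e^{T/2}$.
\end{proposition}

\begin{proof}
Choose $D_0\geq1$ such that $e^{D_0/2}$ is at least $12\|B\|/\varepsilon$ and at least $(2\|B\|/\varepsilon)^2$. Write $D_i=D(g_i)$ and let $k_i,k_i'$ be as in \eqref{eqdecomposition}. Since $B$ commutes with the $\phi_s$, the matrix $P$ is conjugate to $P_1\cdots P_n$, where
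$$P_i=\phi_{D_{i-1}/2}\;C_i\;\phi_{D_i/2},\qquad C_i=k_{i-1}'\,\phi_{s_i}B\,k_i.$$

We first bound $\lambda_1(P)$ from below. We have $\|C_i\|\leq\|B\|e^{4|s_i|}$ and $\Pi C_i\Pi=\nu_i\Pi$, with
$$\nu_i=\beta(\eta_-,C_i\eta_+)=\beta\big(\eta(k_{i-1}'^{-1}\alpha^-),\,\phi_{s_i}B\,\eta(k_i\alpha^+)\big)\geq\varepsilon e^{4|s_i|}$$
by Lemma \ref{lemmapositive}. From \eqref{eqnorms} we get
$$\big\|e^{-2D_{i-1}-2D_i}P_i-\nu_i\Pi\big\|\leq3e^{-D_0/2}\|C_i\|\leq\nu_i/4.$$
Thus $P_i=\nu_ie^{2D_{i-1}+2D_i}S_i$ with $\|S_i-\Pi\|\leq1/4$.

Let $\mathcal C$ be the set of $w\in W$ with $\|w-\Pi w\|\leq\|\Pi w\|$. For $w\in\mathcal C$ we have $\|S_iw-\Pi w\|\leq\frac{\sqrt2}{4}\|\Pi w\|\leq\frac12\|\Pi w\|$. Hence $S_iw\in\mathcal C$ and $\|\Pi S_iw\|\geq\frac12\|\Pi w\|$. Applying this to the powers of $S_1\cdots S_n$ shows that its spectral radius is at least $2^{-n}$. Therefore
$$\lambda_1(P)\geq(\varepsilon/2)^ne^{4T}.$$

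On the other hand, \eqref{eqnorms} gives
$$\lambda_1(P)\lambda_2(P)\leq\prod_{i=1}^n\|{\wedge^2}P_i\|\leq\|B\|^{2n}e^{7T}.$$
Since $T\geq nD_0$, the two inequalities yield
$$\frac{\lambda_1(P)}{\lambda_2(P)}\geq\left(\frac{\varepsilon}{2\|B\|}\right)^{2n}e^{T}\geq e^{T-nD_0/2}\geq e^{T/2}.\qedhere$$
\end{proof}

\section{Construction of the groups}

We first choose $a$, and a preliminary version $c_0$ of $c$, by imposing conditions at the primes that divide $m$. We then use the other primes to move the two closed geodesics far from themselves and from each other.

\subsection{Conditions at the primes dividing $m$}

Let $p$ be a prime and let $\fg_p$ be the Lie algebra of $\bG(\Q_p)$. If $g\in\bG(\Z_p)$ is congruent to $1$ modulo $p^2$, the usual power series defines $\log_pg\in\fg_p$. Let $\cA_p$ be the $\Z_p$-span of $\Ad(\bG(\Z_p))$ in the endomorphisms of $\fg_p$. It is a ring, and it is finitely generated as a $\Z_p$-module because $\bG(\Z_p)$ is compact.

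Fix an integer $N\geq3$ prime to $m$.

\begin{proposition}
\label{proplocal}
There exist $a\in\bG(\Z)$ and $c_0\in\bG(\Z[1/m])\setminus\bG(\Z)$ such that $a\equiv1\bmod N$, such that $c_0ac_0^{-1}\in\bG(\Z)$, and such that for every prime $p$ dividing $m$:
\begin{enumerate}
\item $a$ and $c_0ac_0^{-1}$ are congruent to $1$ modulo $p^2$,
\item $\cA_p\log_pa$ spans $\fg_p$ over $\Q_p$,
\item $\Ad(c_0)\log_pa\in p\,\cA_p\log_pa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $p$ divide $m$. Each simple factor of $\bG$ over $\Q_p$ comes by restriction of scalars from a group of type $\mathrm C_3$ over a $p$-adic field. Such a group is isotropic (Theorem 6.5 in \cite{PR}). Hence $\fg_p$ contains a nilpotent element $Y_p$ with a nonzero component in every simple ideal. Put $L_p=\cA_pY_p$. Its span over $\Q_p$ is invariant under the open subgroup $\bG(\Z_p)$, so it is an ideal, and thus it is all of $\fg_p$. It follows that $L_p$ is compact and open. By Nakayama's lemma,
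\begin{equation}
\label{eqNakayama}
\cA_pY=L_p\qquad\text{for all }Y\in Y_p+pL_p.
\end{equation}

By the Jacobson--Morozov theorem there is a morphism $\SL_2\to\bG$ over $\Q_p$ whose differential sends the standard upper triangular nilpotent matrix to $Y_p$. The image of $\mathrm{diag}(p,p^{-1})$ sends $Y_p$ to $p^2Y_p$. So the open set of all $g\in\bG(\Q_p)$ with $\Ad(g)Y_p\in pL_p$ is not empty. By Theorem \ref{theoSA} there is $c_0\in\bG(\Z[1/m])$ which lies in this set for every $p$ dividing $m$.

The set
$$\Omega_p=\{Y\in Y_p+pL_p\mid\Ad(c_0)Y\in pL_p\}$$
is compact, open and contains $Y_p$. For $j$ large, $\exp(p^j\Omega_p)$ is an open subset of $\bG(\Z_p)$. Its elements and their conjugates by $c_0$ are then in $\bG(\Z_p)$ and congruent to $1$ modulo $p^2$. Using Theorem \ref{theoSA} again, pick $a\in\bG(\Z)$ with $a\equiv1\bmod N$ and $a\in\exp(p^j\Omega_p)$ for all $p$ dividing $m$.

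The element $c_0ac_0^{-1}$ of $\bG(\Z[1/m])$ is integral at the primes dividing $m$, so it lies in $\bG(\Z)$, and (1) holds. By \eqref{eqNakayama} we have $\cA_p\log_pa=p^jL_p$, while $\Ad(c_0)\log_pa\in p^{j+1}L_p$. This gives (2) and (3). Finally, if $c_0$ were in $\bG(\Z)$ it would preserve $pL_p$. We would get $Y_p\in pL_p$ and so $L_p=pL_p$, which is absurd.
\end{proof}

We fix such $a$ and $c_0$. By (2) we have $a\neq1$, and $a$ has infinite order since $a\equiv1\bmod N$. So Section \ref{sectionbending} applies to $a$. It provides the axis $\alpha$, the matrix $B$ and the constant $D_0$.

\subsection{Conditions at the other primes}

Separating totally geodesic submanifolds in congruence covers is a classical device, see \cite{Long}. Here we must do it without changing anything at the primes dividing $m$.

\begin{proposition}
\label{propcollar}
There exist a torsion-free finite index subgroup $\Gamma<\bG(\Z)$ and an element $c\in\bG(\Z)c_0$ such that:
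\begin{enumerate}
\item $\Gamma$ contains $a$ and $b=cac^{-1}$,
\item $\Gamma$ is dense in $\bG(\Z_p)$ for every prime $p$ dividing $m$,
\item $D(g)\geq D_0$ for every $g$ in the set
$$\mathcal E=\big(\Gamma\setminus\langle a\rangle\big)\ \cup\ \big(c^{-1}\Gamma c\setminus\langle a\rangle\big)\ \cup\ \Gamma c\ \cup\ c^{-1}\Gamma.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Lambda=\bG(\Z)$ and consider
$$\mathcal F=\Lambda\ \cup\ c_0^{-1}\Lambda c_0\ \cup\ \Lambda c_0\ \cup\ c_0^{-1}\Lambda.$$
This is a closed discrete subset of $G$. As $a$ and $c_0ac_0^{-1}$ lie in $\Lambda$, it is invariant under multiplication by $\langle a\rangle$ on both sides. If $D(g)<D_0$, the double coset $\langle a\rangle g\langle a\rangle$ contains an element that moves $o$ by less than $D_0+2\ell$. Hence $\mathcal F$ contains only finitely many such double cosets. Let $f_1,\dots,f_r$ represent those that are different from $\langle a\rangle$.

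By Lemma \ref{lemmaclosed} there is a multiple $Q$ of $N$, prime to $m$, such that no $f_i$ is congruent to a power of $a$ modulo $Q$. Define
$$\Gamma=\{\gamma\in\Lambda\mid\gamma\text{ is congruent to a power of }a\text{ modulo }Q\}.$$
Its elements are congruent to $1$ modulo $N$, so it is torsion-free. It contains the principal congruence subgroup of level $Q$, so (2) follows from Theorem \ref{theoSA}. By the same theorem there is $c\in\Lambda c_0$ with $c\equiv1\bmod Q$. Then $b=cac^{-1}$ lies in $\Lambda$ and is congruent to $a$ modulo $Q$. This proves (1).

The set $\mathcal E$ is contained in $\mathcal F$, and it is disjoint from $\langle a\rangle$ because $c_0\notin\Lambda$. Every element of $\mathcal E$ is congruent to a power of $a$ modulo $Q$, so it belongs to none of the double cosets $\langle a\rangle f_i\langle a\rangle$. This proves (3).
\end{proof}

\begin{definition}
With $\Gamma$, $a$ and $b$ as in Proposition \ref{propcollar}, we set
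$$H_m=\langle\,\Gamma,\,t\mid tat^{-1}=b\,\rangle.$$
\end{definition}

Let $p$ divide $m$. Since $b$ is conjugate to $c_0ac_0^{-1}$ in $\bG(\Z)$, Proposition \ref{proplocal} shows that $b\equiv1\bmod p^2$ and that
\begin{equation}
\label{eqdepth}
\log_pb\in p\,\cA_p\log_pa.
\end{equation}

\section{Representations of $H_m$}

\subsection{Hyperbolicity}

\begin{proof}[Proof of Theorem \ref{theoprecise} (1)]
By Proposition \ref{propcollar} (3), the axes $\alpha$ and $c\alpha$ of $a$ and $b$ project to two disjoint simple closed geodesics of length $\ell$ in the closed manifold $\Gamma\backslash X$. Identify them by the isometry that $c$ induces. The resulting compact space has fundamental group $H_m$, and it has curvature at most $-1$ by Proposition II.11.6 in \cite{BH}. Its universal cover is therefore $\CAT(-1)$. In particular $H_m$ is hyperbolic and torsion-free.
\end{proof}

\subsection{The bent representation}

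\begin{proof}[Proof of Theorem \ref{theoprecise} (2)]
Since $B$ commutes with $a$, there is a representation $\rho:H_m\to\GL(W)$ defined by
$$\rho(\gamma)=\gamma\quad\text{for }\gamma\in\Gamma,\qquad\rho(t)=cB.$$
Its coefficients lie in $\cO_E[1/m]$, which is a free $\Z[1/m]$-module of finite rank. So the image of $\rho$ embeds in $\GL_d(\Z[1/m])$ with $d=226\,[E:\Q]$.

Write $\delta(w)=\log\big(\lambda_1(\rho(w))/\lambda_2(\rho(w))\big)$. We will show that $\delta(w)>0$ for all $w\neq1$, and that $\delta(w)\geq\kappa|w|_\infty$ for some $\kappa>0$ independent of $w$. The first inequality implies that $\rho$ is faithful. The second implies that it is $P_1$-Anosov, by Theorem \ref{theoKP}. Both are invariant under conjugation. We use the word metric given by $t$ and a finite generating set of $\Gamma$. By cocompactness there is a constant $C$ such that
\begin{equation}
\label{eqSvarc}
|\gamma|\leq C\big(d(o,\gamma o)+1\big)\qquad\text{for all }\gamma\in\Gamma.
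\end{equation}

Suppose first that $w\in\Gamma\setminus\{1\}$. It is conjugate in $G$ to an element of $\phi_sM$, where $s>0$ is its translation length. Hence $\delta(w)=4s-3s=s$, and $|w|_\infty\leq Cs$ by \eqref{eqSvarc}.

If $w$ is not conjugate into $\Gamma$, we may assume that it is a cyclically reduced word
$$w=t^{\epsilon_1}\gamma_1\,t^{\epsilon_2}\gamma_2\cdots t^{\epsilon_n}\gamma_n,\qquad n\geq1,\quad\epsilon_i=\pm1,\quad\gamma_i\in\Gamma.$$
This means, with indices modulo $n$, that $\gamma_i\notin\langle a\rangle$ when $(\epsilon_i,\epsilon_{i+1})=(1,-1)$ and $\gamma_i\notin\langle b\rangle$ when $(\epsilon_i,\epsilon_{i+1})=(-1,1)$. As $\rho(t^{-1})=Bc^{-1}$, the matrix $\rho(w)$ is conjugate to $Bg_1\cdots Bg_n$, where
$$g_i=\begin{cases}
\gamma_ic&\text{if }(\epsilon_i,\epsilon_{i+1})=(1,1),\\
\gamma_i&\text{if }(\epsilon_i,\epsilon_{i+1})=(1,-1),\\
c^{-1}\gamma_ic&\text{if }(\epsilon_i,\epsilon_{i+1})=(-1,1),\\
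c^{-1}\gamma_i&\text{if }(\epsilon_i,\epsilon_{i+1})=(-1,-1).
\end{cases}$$
In all four cases $g_i\in\mathcal E$, so $D(g_i)\geq D_0$.

In $H_m$ we have $t=b^{-j}ta^j$ and $t^{-1}=a^{-j}t^{-1}b^j$ for all $j\in\Z$. Substituting one of these for the letter $t^{\epsilon_{i+1}}$ multiplies $g_i$ by $a^{-j}$ on the right and $g_{i+1}$ by $a^j$ on the left. When $i=n$ this also requires conjugating $w$. Multiplication by a power of $a$ on the left does not affect $\sigma'$. So we may assume that $|\sigma'(g_i)|\leq\ell$ for every $i$.

With the notation of Proposition \ref{propgap}, we then have $|\sigma(g_i)|\leq|s_i|+\ell$. By \eqref{eqdecomposition},
$$d(o,\gamma_io)\leq d(o,g_io)+2d(o,co)\leq D(g_i)+|s_i|+2\ell+2d(o,co).$$
Since $D(g_i)\geq1$, it follows from \eqref{eqSvarc} that $|w|\leq C'T$ for a constant $C'$ independent of $w$. Proposition \ref{propgap} gives $\delta(w)\geq T/2$. Thus $\delta(w)>0$ and $\delta(w)\geq|w|_\infty/(2C')$.
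\end{proof}

\begin{remark}
The denominators come from $c$ alone. Consider instead the double $\Gamma*_{\langle a\rangle}\Gamma$, and send its two factors to $\Gamma$ and $B\Gamma B$. Proposition \ref{propgap} shows in the same way that this representation is faithful. Its coefficients are in $\cO_E$, so the double is linear over $\Z$.
\end{remark}

\subsection{The $p$-adic obstruction}

\begin{proof}[Proof of Theorem \ref{theoprecise} (3)]
Let $\rho:H_m\to\GL_d(R)$ be a homomorphism, and let $p$ be a prime factor of $m$ which is not invertible in $R$. Since $H_m$ is finitely generated, we may assume that $R$ is a finitely generated ring. Its localization at a maximal ideal containing $p$ is a Noetherian local domain. It is therefore dominated by a discrete valuation ring with the same field of fractions \cite[Tag 00PH]{Stacks}. Let $\KK$ be the corresponding completion. Its absolute value satisfies $|p|<1$ and $|x|\leq1$ for all $x\in R$, and $\KK$ contains $\Q_p$. The norm on $\M_d(\KK)$ given by the largest absolute value of a coefficient is ultrametric and invariant under conjugation by $\rho(H_m)$.

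By Theorem \ref{theosuperrigidity} there is a morphism $\pi:\bG\to\GL_d$ over $\KK$ which agrees with $\rho$ on a finite index normal subgroup $\Gamma_0$ of $\Gamma$. Define a continuous ultrametric seminorm on $\fg_p$ by
$$\|Y\|_\rho=\|d\pi(Y)\|.$$

Let $\gamma\in\Gamma$. The identity $\pi(\gamma g\gamma^{-1})=\rho(\gamma)\pi(g)\rho(\gamma)^{-1}$ holds for $g\in\Gamma_0$, hence for all $g$ by Zariski density. Differentiating, we find that $\|\cdot\|_\rho$ is invariant under $\Ad(\gamma)$. Since $\Gamma$ is dense in $\bG(\Z_p)$, it is invariant under $\Ad(\bG(\Z_p))$. The ultrametric inequality then gives
\begin{equation}
\label{eqcontraction}
\|uY\|_\rho\leq\|Y\|_\rho\qquad\text{for all }u\in\cA_p\text{ and }Y\in\fg_p.
\end{equation}

Let $g$ be $a$ or $b$. For $n$ large $g^{n!}$ lies in $\Gamma_0$, so that $\rho(g)^{n!}=\pi\big(\exp(n!\log_pg)\big)$. As $\pi$ is polynomial and $n!$ tends to $0$ in $\Q_p$,
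$$d\pi(\log_pg)=\lim_{n\to\infty}\frac{\rho(g)^{n!}-1}{n!}.$$
The relation $tat^{-1}=b$ now shows that $d\pi(\log_pb)=\rho(t)\,d\pi(\log_pa)\,\rho(t)^{-1}$. Together with \eqref{eqdepth} and \eqref{eqcontraction}, this gives
$$\|\log_pa\|_\rho=\|\log_pb\|_\rho\leq|p|\,\|\log_pa\|_\rho.$$
Hence $\|\log_pa\|_\rho=0$. By \eqref{eqcontraction}, $d\pi$ vanishes on $\cA_p\log_pa$, which spans $\fg_p$ by Proposition \ref{proplocal}. Since $\bG$ is connected, $\pi$ is trivial. So $\rho$ is trivial on $\Gamma_0$.
\end{proof}

\subsection{Proof of Theorem \ref{theomain} and Corollary \ref{corlattice}}

\begin{proof}[Proof of Theorem \ref{theomain}]
The group $H_m$ is hyperbolic and torsion-free by Theorem \ref{theoprecise} (1). If $m$ is invertible in $R$, then $R$ contains $\Z[1/m]$, and $H_m$ is linear over $R$ by (2). Otherwise (3) shows that no representation of $H_m$ over $R$ is injective on the infinite group $\Gamma$.
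\end{proof}

\begin{remark}
Linearity over a given ring passes to subgroups and, by induction of representations, to finite index overgroups. Hence the groups $H_m$, for $m\geq2$ squarefree, are pairwise non-commensurable.
\end{remark}

\begin{proof}[Proof of Corollary \ref{corlattice}]
Let $L$ be such a lattice and let $f:H_m\to L$ be a homomorphism. We show that $f(\Gamma)$ is finite. Dividing the ambient Lie group by its center and its compact factors changes $L$ by a finite kernel. So we may assume that $L$ has a finite index subgroup $L_1\times\dots\times L_r$, where each $L_i$ is a torsion-free irreducible lattice. Let $H'$ be its preimage in $H_m$. It is enough to prove that $\Gamma\cap H'$ has finite image in each $L_i$.

Suppose that $L_i$ is arithmetic. Then it is linear over $\Z$. Induce the resulting representation of $H'$ to $H_m$. By Theorem \ref{theoprecise} (3), $\Gamma$ has finite image in the induced representation, so $\Gamma\cap H'$ has finite image in $L_i$.

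Suppose that $L_i$ is not arithmetic. By the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen (see \S16.3 of \cite{Morris}), $L_i$ is a lattice in a group locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. The group $\Gamma\cap H'$ has property (T), so it fixes a point of the corresponding real or complex hyperbolic space \cite[Chapter 2]{BHV}. Its image in the discrete group $L_i$ is therefore finite.
\end{proof}

\end{document}
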